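# The threshold of spatial SIR epidemics: sharp asymptotics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the first correction to the mean-field threshold, with its exact constant, for Lalley's spatial SIR epidemic and for range-$R$ bond percolation in every dimension $d\ge2$. For $d=2,3$ the constant is the critical value of super-Brownian motion killed by its own local time, as conjectured by Lalley–Perkins–Zheng and Frei–Perkins. We also prove that this continuum epidemic dies out at criticality. For $d=4,5,6$ we prove the conjectures of Perkins–Zheng and van der Hofstad–Sakai.

## 1. Introduction

We consider two families of graphs. In both, $N$ is the degree and $\rho$ is the number of vertices per unit volume.

* **Villages** [L]. The vertex set is $V=\mathbb Z^d\times\{1,\dots,\rho\}$. Distinct vertices $(x,i),(y,j)$ are adjacent if $\|x-y\|_1\le1$. Put $\sigma^2=2/(2d+1)$.
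* **Range $R$.** The vertex set is $V=\mathbb Z^d/R$. Distinct $x,y$ are adjacent if $\|x-y\|_\infty\le1$. Put $\rho=R^d$ and $\sigma^2=1/3$.

Open each edge independently with probability $p$. The sets $I_k$ of vertices at open distance $k$ from a finite set $I_0$ are the generations of an SIR epidemic. The epidemic threshold is therefore the percolation threshold $p_c$. For $d=1$ it equals 1. For $d\ge2$ the question is how far $Np_c$ lies above the branching-process value 1.

Lalley [L] for $d=1$, and Lalley and Zheng [LZ] for $d=2,3$, found the scaling limit of the critical village epidemic. With a transmission parameter $\theta$, it is the measure-valued process satisfying
$$X_t(\varphi)=\mu(\varphi)+\int_0^tX_s\big(\tfrac12\Delta\varphi+\theta\varphi-L_s\varphi\big)\,ds+M_t(\varphi).\tag{1.1}$$
Here $L_t$ is the density of $\int_0^tX_s\,ds$, and $M(\varphi)$ is a continuous martingale with quadratic variation $\int_0^tX_s(\varphi^2)\,ds$.

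Let $g_t$ be the heat kernel. Call a nonzero finite measure $\mu$ *admissible* if it has compact support and $\int_0^t g_s*\mu(x)\,ds$ is jointly continuous. For $d=2,3$ and admissible $\mu$, Lalley, Perkins and Zheng [LPZ, Theorems 1.2, 1.3, 2.2] proved the following.

* Problem (1.1) is well posed, and $L$ is jointly continuous. The same holds without the killing term.
* There is $\theta_c(d)\in(0,\infty)$ such that $X$ dies out if $\theta<\theta_c$ and survives with positive probability if $\theta>\theta_c$.
* For every compact $K$, almost surely $X_t(K)=0$ for all large $t$.

### Previous results on the threshold

For range $R$, Penrose [Pe] proved that $Np_c\to1$. The best refinements known to us are these.

* **$d=2,3$.** Frei and Perkins [FP] and Hong [H1] proved, respectively, the lower and upper bounds in $cR^{1-d}\le Np_c-1\le CR^{1-d}$. The conjecture that the exact constant is given by $\theta_c$ is raised for villages in [LPZ, §2.2] and stated for range $R$ in [FP, §1.2].
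* **$d=4$.** Perkins and Zheng conjectured $Np_c-1\sim 9\log R/(2\pi^2R^4)$. Hong [H2] proved the lower bound.
* **$d=5,6$.** Van der Hofstad and Sakai [HS] conjectured that their formula for $d>6$ remains valid. Hong [H2] proved a lower bound with a strictly smaller constant.
* **$d>6$.** The sharp asymptotics were proved in [HS] by the lace expansion.

For $d=4,5,6$ we know of no earlier upper bound of the correct order.

### New results

Theorems 1 and 3 hold for both families as $N\to\infty$.

**Theorem 1.** For $d=2,3$,
$$Np_c-1\sim\theta_c(d)\,(\rho\sigma^d)^{-2/(6-d)}.$$

For range $R$ this is $\sqrt3\,\theta_c(2)/R$ when $d=2$ and $3\theta_c(3)/R^2$ when $d=3$. The numerical factors disappear in the normalisation of [FP].

**Theorem 2.** For $d=2,3$ and $\theta=\theta_c(d)$, the solution of (1.1) from any admissible $\mu$ dies out almost surely.

**Theorem 3.** Let $P$ be the transition matrix of simple random walk on the graph, and let $u_m=\lim_{N}NP^m(0,0)$. Then
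$$Np_c-1\sim\frac{\log\rho}{8\pi^2\sigma^4\rho}\quad(d=4),\qquad Np_c-1\sim\frac1N\Big(1+\sum_{m\ge3}\frac{m+1}2u_m\Big)\quad(d\ge5).$$

For range $R$, $u_m$ is the probability that a sum of $m-1$ independent uniform points of $[-1,1]^d$ lies in $[-1,1]^d$. So Theorem 3 gives the conjectured constants for $d=4,5,6$.

### Method

The main difficulty is to deduce survival of the discrete epidemic from survival of its limit. We use the following inequality. It was conjectured by Kozma and Nitzan [KN] and proved in 2026 [A, O]. See [Go, Theorem 1] for a complete proof, and also [BR].

**Gluing inequality.** For independent bond percolation on a finite graph with arbitrary edge probabilities, any vertex $o$ and any nonempty vertex sets $A,T$,
$$\mathbb P(o\leftrightarrow T)\ge\mathbb P(o\leftrightarrow A)\min_{x\in A}\mathbb P(x\leftrightarrow T).\tag{1.2}$$

The cited statement has a single target vertex. To get (1.2), join $T$ to a new vertex by edges of probability one.

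Our scheme of seeds, targets and renormalisation follows [KN], which builds on [GM]. Those arguments open or close finitely many edges at a cost that degenerates as $N\to\infty$. We need estimates that are uniform in $N$, even though a single vertex survives with vanishing probability. These are supplied by Lemmas 4.2–4.5. The proof of Theorem 3 is separate and does not use (1.2).

## 2. Preliminaries

Limits are taken along an arbitrary sequence $N\to\infty$ in one family. Constants $c,C$ do not depend on $N$. We identify sets with their indicator functions and write $\langle\cdot,\cdot\rangle$ for the inner product of $\ell^2(V)$. Paths are self-avoiding, while walks need not be.

Both graphs are Cayley graphs of abelian groups, with the symmetries of the cube about each vertex. A *cell* is a village, or a set $V\cap(v+[0,1)^d)$ with $v\in\mathbb Z^d$. Each cell is a clique of size $\rho\asymp N$.

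**Scales.** Put
$$n=\lfloor(\rho\sigma^d)^{2/(6-d)}\rfloor\ \ (d=2,3),\qquad n=N/\log N\ \ (d=4),\qquad n=N\ \ (d\ge5).$$
Let $\iota=1/\lfloor\sigma\sqrt n\rfloor$, and let $\hat x$ be $\iota$ times the position of $x$. Unless stated otherwise, distances are $\ell^\infty$ distances in these rescaled coordinates. A subset of $\mathbb R^d$ is identified with the vertices in it.

Write $\Lambda_r(x)$ for the closed ball and $\Lambda_r=\Lambda_r(0)$. Edges have length at most $\iota$, and integer translations are automorphisms. Each cell lies in one half-open unit cube of the integer grid.

**Random walk.** With $h_k=N^{-1}k^{-d/2}$, for $k\ge1$ and large $N$ we have, entrywise,
$$P^k\le Ch_k,\qquad P\le CP^2.\tag{2.1}$$
In the original coordinates, as $\min(k,N)\to\infty$,
$$\sup_x\Big|\rho k^{d/2}P^k(0,x)-(2\pi\sigma^2)^{-d/2}e^{-|x|^2/(2\sigma^2k)}\Big|\to0.\tag{2.2}$$
The second bound in (2.1) holds because adjacent vertices have at least $cN$ common neighbours. The rest is the usual Fourier proof of the local limit theorem. For range $R$, the characteristic function $\phi$ on $[-\pi R,\pi R]^d$ satisfies $|\phi(u)|\le1-c(|u|^2\wedge1)$ and $\int\phi^2\le C$. For villages, $P^k$ is $\rho^{-1}$ times the kernel of a lazy nearest-neighbour walk, up to an error of at most $N^{-k}$.

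**Tree-graph bounds** [AN]. Suppose $z=Np<1$ and let $G=\sum_{k\ge0}z^kP^k$. Then $\mathbb P(x\leftrightarrow y)\le G(x,y)$. Mark vertices independently, $y$ with probability at most $f(y)$, and let $\mathcal C$ be the set connected to a mark. The BK inequality gives $\mathbb P(x\in\mathcal C)\le Gf(x)$ and
$$\mathbb P(x,x'\in\mathcal C)\le\mathbb P(x\in\mathcal C)\mathbb P(x'\in\mathcal C)+\sum_uGf(u)G(u,x)G(u,x').\tag{2.3}$$

**Oriented comparison.** Consider the sites $v\in\mathbb Z_+^2$ in order of increasing $v_1+v_2$. Examine the origin. Examine another site $v$ exactly when $v-e_1$ or $v-e_2$ has succeeded. Comparison with oriented site percolation gives a universal $\varepsilon_0>0$ with the following property.

> **(OP)** Suppose the origin succeeds with positive probability, and every other examined site succeeds with conditional probability at least $1-\varepsilon_0$ given the past. Then with positive probability infinitely many sites succeed.

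We regard $\mathbb Z_+^2$ as a subset of $\mathbb Z^d$.

## 3. Dimensions 2 and 3: scaling limit and lower bound

In Sections 3 and 4, $d\in\{2,3\}$. Then $N\asymp n^{3-d/2}$, and a unit cube contains $(1+o(1))n^3$ vertices. For fixed $T$,
$$\sum_{k\le Tn}h_k=o(1/n),\qquad\sum_{k\ge1}k(1-1/n)^kh_k\le\frac Cn,\qquad\sum_{n\le k\le Tn}h_k\le\frac C{n^2}.\tag{3.1}$$

**Lemma 3.1.** Suppose $Np\le1+C/n$. Let $A_k(x)$ be the event that an open path of length $k$ starts at $x$. Then:

(a) $\mathbb P(A_n(x))\le C/n$.

(b) $\mathbb P(x\leftrightarrow\Lambda_1(x)^c)\le C/n$.

(c) $\mathbb P(A_{2n}(x)\cap A_{2n}(y))\le C/n^2$ for $x\ne y$.

(d) For $M\ge3$, the probability that an open path from $x$ of length at most $2n$ leaves $\Lambda_M(x)$ is at most $Ce^{-cM^2}/n$.

*Proof.* Suppose that each neighbour $y$ of $x$ has a required open continuation avoiding $x$ with probability at most $w(y)\le1$. By Harris' inequality, the probability that $x$ has an open edge followed by such a continuation is at most
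$$1-\prod_{y\sim x}(1-pw(y))\le F(Pw(x)),\qquad F(u)=1-e^{-(1+C/n)u}.$$
On $[0,1]$ we have $F(u)\le(1+C/n)u-u^2/4$. Iterating from $u=1$ proves (a).

For (b), let $r$ be the unscaled distance to a coordinate half-space, and put $w=1\wedge(Kr^{-2}+K/n)$. Where $w<1$, Taylor's formula gives $Pw\le w+Cw^2/K$, and also $w/n\le w^2/K$. Hence $F(Pw)\le w$ for large $K$. By induction on path length, simultaneously over all subgraphs, $w$ bounds the probability of reaching the half-space. Sum over $2d$ half-spaces.

For (c), take an open path $\pi$ of length $2n$ from $x$ and one of length $n$ from $y$. If they are disjoint, use BK and (a). Otherwise stop the second path at its first vertex $u$ on $\pi$. If $u$ is in the first half of $\pi$, we get a path from $x$ to $y$ through $u$ of length at most $2n$, and a disjoint occurrence of $A_n(u)$. This has probability at most $(C/n)\sum_{k\le2n}(k+1)h_k$. If not, we get a path from $x$ to $y$ with length in $[n,3n]$. Both probabilities are $O(n^{-2})$ by (3.1).

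For (d), cut the path at its first exit from $\Lambda_{M-2}(x)$. The expected number of such open initial segments is at most $Ce^{-cM^2}$, by Hoeffding's maximal inequality. Apply BK and (b) to the remainder. ∎

The next statement is essentially known for villages [LZ]. For range $R$ it is conjectured in [FP], where an unpublished proof by Zheng for $d=2$ is reported.

**Proposition 3.2.** Let $Np=1+\theta_N/n$ with $\theta_N\to\theta$, and put $X^N_t=n^{-1}\sum_{x\in I_{\lfloor nt\rfloor}}\delta_{\hat x}$. If $X^N_0\to\mu$ with $\mu$ admissible, then $X^N$ converges in law in Skorokhod space to the solution of (1.1).

*Proof.* Fix a time horizon $k\le Tn$. Put $z=Np$ and $H_k=I_0\cup\dots\cup I_k$. Given the past, each $y\notin H_k$ joins $I_{k+1}$ independently, with probability $1-(1-p)^{NPI_k(y)}$. Thus
$$I_{k+1}=zPI_k-\kappa_k+\xi_{k+1},\qquad0\le\kappa_k=zH_k\cdot PI_k+O\big((PI_k)^2\big).\tag{3.2}$$
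The variables $\xi_{k+1}(y)$ are conditionally independent and centred, with variances at most $zPI_k(y)$.

*Moments.* Clearly $\mathbb E|I_k|\le Cn$. Two ancestral lines in a breadth-first forest are either disjoint, or share an initial segment and are then disjoint. So for $i=1,2$,
$$\mathbb E\langle I_k,P^iI_l\rangle\le Cn^2h_{k+l+i}+Cn\sum_{j\le k\wedge l}h_{k+l+i-2j}.$$
By (3.1),
$$\mathbb E\sum_k\langle I_k,P^iI_k\rangle=o(n),\qquad\mathbb E\langle H_k,P^iH_k\rangle\le Cn,\qquad\mathbb E\sum_k\|\kappa_k\|_1\le Cn.\tag{3.3}$$
In particular, $\|PH_k\|_\infty\le C\|P^2H_k\|_\infty\le CN^{-1/2}\|PH_k\|_2\to0$ in probability.

*The killing term.* Let $\varphi\ge0$ be bounded with bounded derivatives. Put $k=\lfloor nt\rfloor$ and $K^N_t=n^{-1}\sum_{l<k}\langle\varphi,\kappa_l\rangle$. By (3.3),
$$K^N_t=\frac1n\sum_{1\le l<k}\langle P(\varphi H_{l-1}),I_l\rangle+o_{\mathbb P}(1).$$
Substitute (3.2) for $I_l$. The $\kappa$ terms contribute $\|PH_k\|_\infty O_{\mathbb P}(1)=o_{\mathbb P}(1)$. The $\xi$ terms form a martingale. Since $PH_k\le1$, its variance is at most $Cn^{-2}\mathbb E\|PH_k\|_2^2\to0$.

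In the remaining term use $P(\varphi H_l)=(\varphi+O(\iota))PH_l$ and
$$2\sum_{l\le k}PH_l\cdot PI_l=(PH_k)^2+\sum_{l\le k}(PI_l)^2.$$
Together with (3.3), these give
$$K^N_t=\frac1{2n}\langle\varphi,(PH_k)^2\rangle+o_{\mathbb P}(1).\tag{3.4}$$

*Smoothing.* Let $G=(\mathrm{Id}-(1-1/n)P)^{-1}$. Summing (3.2) shows that $H_k=G(f+\sum_{l\le k}\xi_l)$ for a random function $f$ with $\mathbb E\|f\|_1\le Cn$. The $\xi_l(y)$ are orthogonal, with total variance at most $Cn^2$. So every convolution operator $A$ satisfies
$$\mathbb E\|AH_k\|_2\le Cn\|AG\delta_0\|_2.$$
Take $A=P-P^{j+1}$ with $j=\lfloor\varepsilon n\rfloor$. The operator $(\mathrm{Id}-P)G$ has norm at most 2, so
$$\|AG\delta_0\|_2^2\le4\|(P+\dots+P^j)\delta_0\|_2^2\le Cj^{2-d/2}/N\le C\varepsilon^{1/2}/n.$$
Work in the $L^2$ space of $n^{-3}$ times counting measure. We have shown that $nPH_k$ is within $C\varepsilon^{1/4}$ of $nP^{j+1}H_k$ in mean. By (2.2), the latter is within $o_{\mathbb P}(1)$ of $g_\varepsilon*\nu^N_t$, where $\nu^N_t=\int_0^tX^N_s\,ds$.

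*Passing to the limit.* The epidemic is dominated by a branching random walk. After rescaling, this converges to super-Brownian motion with drift $\theta$ (Watanabe's theorem; see [FP, Proposition 4.3] for range $R$). Let $\bar L$ be the continuous local time of that limit.

Along a subsequence, $\nu^N$ converges jointly with the branching random walk to a process $\nu$. Define $L_t(x)$ as the upper limit of the averages of $\nu_t$ over cubes shrinking to $x$, as in [LPZ, §2.1]. By domination, $L_t$ is a density of $\nu_t$, and $0\le L_t-L_s\le\bar L_t-\bar L_s$ for $s\le t$. Hence $t\mapsto L_t(x)$ is continuous.

By (3.4) and the smoothing estimate, $K^N_t$ converges jointly to $\frac12\int\varphi L_t^2\,dx$. The convergence is locally uniform in $t$, since $K^N$ is increasing and its limit is continuous.

The other terms obtained by testing (3.2) against $\varphi/n$ are standard. The drift is $\int_0^tX^N_s(\frac12\Delta\varphi+\theta\varphi)ds+o_{\mathbb P}(1)$. The martingale is bounded in $L^2$, and by (3.3) its predictable variation is $\int_0^tX^N_s(\varphi^2)ds+o_{\mathbb P}(1)$. The fourth moments of its jumps sum to $O(1/n)$. Domination gives compact containment.

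Therefore $X^N$ is tight with continuous limits [Per, Theorem II.4.1]. Each limit satisfies (1.1) with killing term $\frac12\int\varphi L_t^2\,dx$. Since $X_s(dx)\,ds=dx\,d_sL_s(x)$ and $L$ is continuous in time, this term equals $\int_0^tX_s(L_s\varphi)\,ds$. Uniqueness for (1.1) completes the proof. ∎

Write $\theta_N^*=n(Np_c-1)\ge0$.

**Proposition 3.3.** $\liminf\theta_N^*\ge\theta_c$.

*Proof.* Otherwise there is $\theta<\theta_c$ such that $\theta_N^*\le\theta-c$ along a subsequence. Take $Np=1+\theta/n$. The mean-field bound $\mathbb P(0\leftrightarrow\infty)\ge(p-p_c)/p$ [DT] gives $\mathbb P(0\leftrightarrow\infty)\ge c/n$.

Let $W$ count the vertices of $[0,1)^d$ in infinite clusters. Then $\mathbb EW\ge cn^2$, and $\mathbb EW^2\le Cn^4$ by Lemma 3.1(a,c). So $\mathbb P(W\ge cn^2)\ge c$.

Let $I_0$ contain each vertex of this cube independently with probability $n^{-2}$. Then $\mathbb P(I_0\leftrightarrow\infty)\ge c$, and $X_0^N$ tends in probability to Lebesgue measure on the cube. By Lemma 3.1(a), for every $t$,
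$$c\le\mathbb P(I_0\leftrightarrow\infty)\le\mathbb E\big[1\wedge CX^N_t(1)\big].$$
Proposition 3.2 now gives $\mathbb P(X_t\ne0)\ge c$ for all $t$. This contradicts $\theta<\theta_c$. ∎

## 4. Survival of the limit implies percolation

**Proposition 4.1.** Let $\theta>0$. Suppose the solution of (1.1) from some admissible $\mu$ survives with positive probability. If $Np=1+\theta_N/n$ with $\theta_N\to\theta$, then there is percolation for all large $N$.

*Proof of Theorems 1 and 2.* Survival at $\theta>0$ implies $\limsup\theta_N^*<\theta$. Indeed, otherwise the subcritical parameters $\theta_N=(\theta\wedge\theta_N^*)-1/N$ tend to $\theta$ along a subsequence, contradicting Proposition 4.1.

Letting $\theta\downarrow\theta_c$ and using Proposition 3.3 gives $\theta_N^*\to\theta_c$, which is Theorem 1. Survival at $\theta_c$ would then give $\theta_c<\theta_c$. This proves Theorem 2. ∎

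The rest of this section proves Proposition 4.1. We may pass to subsequences freely.

By local extinction, a surviving $X$ charges the complement of every compact set. So Proposition 3.2 gives $s_*>0$ and $M_0$ such that, for every $M$ and every sequence of parameters tending to $\theta$,
$$\liminf\mathbb P(\Lambda_{M_0}\leftrightarrow\Lambda_M^c)\ge s_*,\qquad\liminf n\,\mathbb P(0\leftrightarrow\Lambda_M^c)\ge s_*.\tag{4.1}$$
The second inequality comes from a union bound over the $O(n)$ initial vertices.

Give the edges independent uniform labels $\zeta_e$, and call $e$ *$p'$-open* if $\zeta_e\le p'$.

### 4.1 Seeds

An *$L$-face* of a vertex $x$ is a set of the form
$$\{y:\ \epsilon_i(\hat y_i-\hat x_i)>L,\quad0\le\epsilon_k(\hat y_k-\hat x_k)\le L+1\text{ for all }k\},$$
where $i\le d$ and $\epsilon\in\{\pm1\}^d$. There are $m=d2^d$ faces. They cover $\Lambda_{L+1}(x)\setminus\Lambda_L(x)$, and the symmetries fixing $x$ permute them transitively.

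**Lemma 4.2.** For each $\varepsilon\in(0,1)$ there are $M\in\mathbb N$ and $\delta\in(0,1]$ such that the following holds for every integer $L\ge M$ and all large $N$.

Put $p_0=p-\delta/(nN)$. Let $F$ be an $L$-face of $x$ and let $S\supset\Lambda_{M+1}(x)$ be finite. Let $\mathcal S$ be the $\sigma$-field generated by the set of $p_0$-open edges in $S$. Call $x$ a *seed* if a $p_0$-open path of length $2n$ in $S$ starts at $x$, and
$$\mathbb P\big(x\not\leftrightarrow F\text{ in }\Lambda_{L+1}(x)\mid\mathcal S\big)\le\varepsilon.$$
Then being a seed is an increasing event of probability at least $s_*/(10mn)$.

*Proof.* Monotonicity is clear. By Lemma 3.1(b) we may assume that $a(M)=\lim n\mathbb P(0\leftrightarrow\Lambda_M^c)$ exists for all integers $M\ge1$. It decreases to a limit $a(\infty)$.

Put $\varepsilon_1=(\varepsilon/2)^m$. Choose $M$ so that $a(M)-a(\infty)\le\varepsilon_1s_*/8$ and the bound in Lemma 3.1(d) is at most $s_*/(8n)$. Next choose $\delta$ so that $n\mathbb P_{p_0}(0\leftrightarrow\Lambda_M^c)\ge s_*/2$ for all large $N$. If no such $\delta$ existed, a diagonal sequence would contradict (4.1).

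Let $\mathcal S_0$ be generated by the $p_0$-open edges in $\Lambda_{M+1}(x)$. Let $E\in\mathcal S_0$ be the event that a $p_0$-open path from $x$ leaves $\Lambda_M(x)$, but none of length at most $2n$ does. Then
$$n\mathbb P(E)\ge3s_*/8,\qquad n\mathbb P(E,\ x\not\leftrightarrow\Lambda_L(x)^c)\le\varepsilon_1s_*/8+o(1).$$
By Markov's inequality, with probability at least $s_*/(5n)$ both $E$ and $\mathbb P(x\not\leftrightarrow\Lambda_L(x)^c\mid\mathcal S_0)\le\varepsilon_1$ hold. In that case, by Harris' inequality, some face is missed with conditional probability at most $\varepsilon/2$.

By symmetry, $E$ holds and the specified face $F$ has this property on an event of probability at least $s_*/(5mn)$. Given that event, $x$ is a seed with probability at least $1/2$, again by Markov's inequality. ∎

### 4.2 A thinned exploration

The following setting is used through Section 4.4. Let $B$ be a closed rectangle with integer corners, and let $B_j$ be its closed $j$-neighbourhood. Let $L\ge w$ be integers, and suppose all sides of $B$ are at least $w$.

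Consider independent percolation on a finite subgraph, with edge probabilities $p_e$. We require that every edge inside $B_{w+L+2}$ is present and has $p_e=p$. The other probabilities are arbitrary. Fix a vertex $o\notin B_{w+L+2}$.

Constants below do not depend on $B,w,L$, or on the other edges. How large $N$ must be may depend on $w$, $L$ and the side lengths of $B$, but not on the other edges.

Fix integers $q\ge6$ and $3\le j\le w$. Let $t(x)$ be the distance from $\hat x$ to $\mathbb R^d\setminus B_j$.

Initially only $o$ is discovered. While there is a discovered, unprocessed vertex $x$ with $t(x)<1$, choose one by a fixed rule and *process* it. This means that for each undiscovered neighbour $y$ we ask whether
$$\zeta_{xy}\le p_{xy}\big(1-t(x)^q/n\big),\tag{4.2}$$
and declare $y$ discovered if so.

Let $H$ be the final set of processed vertices, $U$ the set of other discovered vertices, and $\mathcal T$ the record of the answers. All of $H\cup U$ is connected to $o$. Given $\mathcal T$, the labels are independent, and those of edges not touching $H$ are still uniform. The thinning in (4.2) leaves some open edges at $H$ undetected. We will use these edges to attach seeds.

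For a cell $v$ put $H_v=|H\cap v|$, $\bar H_v=H_v\wedge(\rho/n)$ and $t_v=\min_vt$. Define
$$\Phi=\frac1{n^2}\sum_vt_v^{2q-4}\bar H_v,\qquad\Psi=\frac{|U|}n+\frac1{n^2}\sum_{x\in H}t(x)^{2q}.$$
Because of the truncation, each unit cube contributes a bounded amount to $\Phi$. So the next lemma says that a large front must be spread over many cubes. Its proof is a stochastic version of the test-function proof of the Keller–Osserman estimate.

**Lemma 4.3.** There is $C_1=C_1(q)$ such that $\mathbb Ee^{\Psi-C_1\Phi}\le2$ for large $N$.

*Proof.* Let $\psi=t^{2q}$. For large $N$, $\psi\le2$ on all neighbours of processed vertices. When $x$ is processed, let $D_x$ be the sum of $\psi$ over the newly discovered vertices. Let $k_x$ be the number of vertices processed earlier in the cell $v$ of $x$. These are neighbours of $x$ and cannot be discovered again. Hence
$$\log\mathbb E\big[e^{D_x/n}\mid\text{past}\big]\le\frac1n\Big[\Big(1+\frac Cn\Big)P\psi(x)-\frac{k_xt_v^{2q}}N\Big].\tag{4.3}$$
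Also $\sum_{x\in H}D_x\ge|U|+\sum_H\psi$.

The function $\psi$ is a minimum of $2q$-th powers of positive parts of affine functions. Apply Taylor's formula to the one that attains the minimum at $x$. This gives
$$\Big(1+\frac Cn\Big)P\psi(x)-\Big(1-\frac1n\Big)\psi(x)\le\frac Cn\Big(t_v^{2q-2}+\iota^{2q-2}\mathbf 1_{x\in B_{j+1}}\Big).$$
The total contribution of the last term is a deterministic $o(1)$. So the supermartingale defined by (4.3) yields
$$\mathbb E\exp\Big(\Psi-\frac1n\sum_v\Big[\frac Cnt_v^{2q-2}H_v-\frac{t_v^{2q}H_v(H_v-1)}{2N}\Big]\Big)\le1+o(1).$$

It remains to bound each bracket by $(C_1/n)t_v^{2q-4}\bar H_v$. If $H_v\le\rho/n$, this holds because $t_v<1$ whenever $H_v>0$. If $H_v>\rho/n$, then $H_v(H_v-1)\ge H_v^2/2$. Maximising the resulting quadratic in $H_v$ bounds the bracket by $C^2t_v^{2q-4}N/n^2$, which suffices since $N\asymp\rho$. ∎

**Lemma 4.4.** Given $K$ and $\eta>0$, there is $J=J(K,\eta,q)$ with the following property. If $w\ge3J$ and $N$ is large, then for some $j\in\{3,6,\dots,3J\}$,
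$$\mathbb P(o\leftrightarrow B,\ \Phi\le K)\le2\eta.$$

*Proof.* Choose $K'$ with $2e^{C_1K-K'}\le\eta$. Let $R_j$ be the event that $o$ is connected to the interior of $B_j$. There is no thinning where $t=0$, so $R_j$ occurs exactly when a vertex with $t>0$ is discovered. Thus $E_j=R_j\cap\{\Psi\le K'\}$ is an event about the record. By Lemma 4.3 it suffices to find $j$ for which $E_j$ has probability at most $\eta$.

Let $\mathbb Q_j$ be the law of the record, and $\mathbb Q_j^0$ its law when the thinning factor in (4.2) is omitted. Under $\mathbb Q_j^0$, the likelihood ratio of one answer at $x$ has conditional second moment at most $\exp(2p\,t(x)^{2q}/n^2)$. At most $N$ questions are asked at $x$. It follows that
$$\int_{E_j}\Big(\frac{d\mathbb Q_j}{d\mathbb Q_j^0}\Big)^2d\mathbb Q_j^0\le e^{CK'}.$$
By Cauchy–Schwarz, $\mathbb Q_j(E_j)^2\le e^{CK'}\mathbb Q_j^0(E_j)$.

Now run the unthinned exploration. On $R_{j-3}$, some $u\in U$ is joined to $\Lambda_1(u)^c$ by an open path avoiding $H$. On $E_j$ we have $|U|\le K'n$. By Lemma 3.1(b) and Harris' inequality, with conditional probability at least $e^{-CK'}$ there is no such $u$. Therefore
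$$\mathbb Q_j(E_j)^2\le e^{CK'}\,\mathbb P(R_j\setminus R_{j-3}).$$
The events on the right are disjoint. Take $J\ge e^{CK'}/\eta^2$. ∎

### 4.3 Attaching a seed

Fix $\varepsilon$, take $M,\delta$ from Lemma 4.2, and assume $w\ge4M+30$. Fix an $L$-face $F(x)$ for every $x\in B_w$.

Let $b$ be a half-open unit grid cube meeting $\{0<t<1\}$. Move each coordinate of its lower corner by $M+7$ towards the centre of $B$, and call the resulting point $y_b$. Put
$$W_b=\Lambda_{M+10}(y_b)\cap\{t>0\},\qquad S_b=W_b\cap\{t\ge3\}\supset\Lambda_{M+3}(y_b).$$
Let $\mathcal G_b$ be the set of $x\in\Lambda_2(y_b)$ that are seeds relative to $S_b$ and $F(x)$. Let $E_b$ be the event that $\mathcal G_b$ is joined to $H\cup U$ by an open path in $W_b$.

**Lemma 4.5.** There are an integer $\gamma\ge1$, depending only on $d$, and $c=c(\varepsilon,q)>0$ with the following property. For each $s\in(0,1/2]$ and all large $N$,
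$$\mathbb P(E_b\mid\mathcal T)\ge c\,s^{q+\gamma}\,n^{-2}\sum_{v\subset b,\ t_v\ge2s}\bar H_v.$$

*Proof.* Condition on $\mathcal T$ throughout. Put $H'=H\cup U\subset\{t<2\}$, $D=W_b\cap\{t>s\}$ and $r=s^q$. Every edge from $H'\cap D$ to $D\setminus H'$ is open with probability at least $pr/n$.

Choose $A\subset H$ with $\lceil\bar H_v\rceil$ vertices in each cell of the sum. Let $p_-=(1-1/n)/N\le p_0$, and let $G$ be the corresponding Green function. Since $PA\le C/n$,
$$\|GA\|_\infty\le C.\tag{4.4}$$

Define an auxiliary configuration $\tilde\omega$ on $D$. An edge not touching $H'$ belongs to it if it is $p_-$-open. An edge touching $H'$ belongs to it according to a fresh coin of probability $p_-$. Thus $\tilde\omega$ is ordinary $p_-$-percolation on $D$. Independently mark each vertex of $A$ with probability $r/n$.

Call a walk *inward* if it never visits $\{t<2\}$ after visiting $\{t\ge3\}$. Let $\mathcal C$ be the set of endpoints of inward $\tilde\omega$-open paths starting at marks. Let $\mathcal G^+$ consist of $\mathcal G_b$ and all vertices joined to it by an open edge within a cell.

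*Step 1: $\mathbb P(E_b)\ge c\,\mathbb P(\mathcal C\cap\mathcal G^+\ne\emptyset)$.*

Let $\mathcal K$ be the set connected to $\mathcal G^+$ by $\tilde\omega$-open paths in $D\setminus H'$. Condition on $\mathcal K$ and on the labels inside $S_b$. Let $k$ be the number of edges of the graph between $\mathcal K$ and $H'\cap D$. If any of them is open, then $E_b$ occurs. So $E_b$ has conditional probability at least $\frac12(1\wedge kpr/n)$.

On the other hand, an inward $\tilde\omega$-open path from a mark to $\mathcal G^+$ first enters $\mathcal K$ through one of these $k$ edges. Before that it avoids $\mathcal K$. It also avoids $S_b$, because it is inward and $H'\subset\{t<2\}$. The $\tilde\omega$-states of the edges it has used up to this entry are therefore unaffected by the conditioning. By (4.4), such a path exists with conditional probability at most $1\wedge Ckpr/n$. This proves Step 1.

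*Step 2: $\mathbb E|\mathcal C\cap\Lambda_1(y_b)|\ge cs^{\gamma/2}r|A|$.*

Let $(Z_i)_{i\le n}$ be random walk from $x\in A$. Let $\mathcal A$ be the event that it stays in $D$, is inward, and lies in $\Lambda_1(y_b)$ for $n/2\le i\le n$. We claim that $\mathbb P(\mathcal A)\ge cs^d$ for large $N$.

By Donsker's theorem it suffices to consider Brownian motion. Apply the gambler's ruin estimate in each coordinate. With probability at least $cs^d$, up to time $1/4$ the motion stays in $\{t>s\}$ and within distance 1 of its start, and it ends with $t>3/4$. With probability at least $c$, it then follows the segment to $y_b$ within distance $1/8$ until time $1/2$, and remains in $\Lambda_1(y_b)$ until time 1. This trajectory is inward because $t$ is concave on $B_j$. The claim follows.

By (3.1), the walk is self-avoiding with probability $1-o(1)$. Put
$$\Upsilon=\sum_{0\le i<l\le n}(G-\mathrm{Id})(Z_i,Z_l).$$
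By (3.1), $\mathbb E\sum_{l\le n}(G-\mathrm{Id})(u,Z_l)\le C/n$, uniformly in $u$ and in the starting point. Khas'minskii's lemma gives a uniform exponential moment for $n$ times this sum. Jensen's inequality over $i$ then gives $\mathbb Ee^{c_0\Upsilon}\le2$, where $c_0$ depends only on $d$. Hence, with probability at least $cs^d$, the walk is self-avoiding, satisfies $\mathcal A$, and has
$$\Upsilon\le C+(d/c_0)\log(1/s).\tag{4.5}$$

For a path $\pi$ from $x\in A$ of length at most $n$, let $O_\pi$ be the following event: $x$ is marked, $\pi$ is $\tilde\omega$-open, and no $\tilde\omega$-open path edge-disjoint from $\pi$ joins a vertex of $\pi$ to another vertex of $\pi$ or to a mark other than $x$. Paths of length zero to a mark are included.

The events $O_\pi$ are disjoint for distinct paths with the same endpoint. By (4.4), the probabilities of the forbidden paths sum to at most $\Upsilon(\pi)+C$. Harris' inequality gives
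$$\mathbb P(O_\pi)\ge\frac rn\,p_-^{|\pi|}\,e^{-2\Upsilon(\pi)-C}.$$
Sum this over $x\in A$ and over inward paths in $D$ that have length in $[n/2,n]$ and end in $\Lambda_1(y_b)$. By (4.5), Step 2 holds for any integer $\gamma\ge2d+4d/c_0$.

*Step 3: overlap.*

Put $f=(r/n)GA$. Then $f\le C/n$ and $\|f\|_1=r|A|$. By Cauchy–Schwarz and (3.1),
$$\sum_v\big(G\mathbf 1_v(u)\big)^2\le2+2\rho\|(G-\mathrm{Id})\delta_u\|_2^2\le C\rho/n.$$
So (2.3) gives $\sum_v\mathbb E|\mathcal C\cap v|^2\le C(\rho/n)r|A|$.

Write $\kappa=\rho/n$. For $Y\ge0$ and $\lambda\ge1$ we have $Y\wedge\kappa\ge Y/\lambda-Y^2/(\lambda^2\kappa)$. Take $\lambda$ to be a large multiple of $s^{-\gamma/2}$, and sum over the cells meeting $\Lambda_1(y_b)$. Step 2 gives
$$\sum_v\mathbb E\big[|\mathcal C\cap v|\wedge\kappa\big]\ge cs^\gamma r|A|.$$
For each of these cells, Lemma 4.2 gives $\mathbb E|\mathcal G_b\cap v|\ge c\kappa$, and Lemma 3.1(a,c) gives $\mathbb E|\mathcal G_b\cap v|^2\le C\kappa^2$. Hence $\mathbb E[|\mathcal G_b\cap v|\wedge\kappa]\ge c\kappa$.

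Summing over the same cells, put
$$Y=\sum_v(|\mathcal C\cap v|\wedge\kappa)(|\mathcal G_b\cap v|\wedge\kappa).$$
Both random sets are increasing, so Harris' inequality gives $\mathbb EY\ge c\kappa s^\gamma r|A|$. There are $O(n^3/\rho)$ cells, so $Y\le Cn\rho$.

Condition on $\tilde\omega$, the marks, and the set of $p_0$-open edges in $S_b$. If $\mathcal C$ and $\mathcal G_b$ are disjoint, there are at least $Y$ edges between them within cells. These are open independently, each with probability at least $\delta/(nN)$. Thus
$$\mathbb P(\mathcal C\cap\mathcal G^+\ne\emptyset)\ge\mathbb E\big[1-e^{-\delta Y/(nN)}\big]\ge\frac{c\,\mathbb EY}{n\rho}\ge\frac{cs^{q+\gamma}|A|}{n^2}.$$
Step 1 completes the proof. ∎

### 4.4 Gluing

From now on $q=\gamma+5$, so that $2q-4=q+\gamma+1$.

**Lemma 4.6.** For each $\eta\in(0,1)$ there is $w$ such that the following holds in the setting of Section 4.2, for all large $N$. If $T$ contains an $L$-face of every vertex of $B_w$, then
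$$\mathbb P(o\leftrightarrow T)\ge\mathbb P(o\leftrightarrow B)-5\eta.$$

*Proof.* Choose the faces $F(x)\subset T$, and take $\varepsilon=\eta^2/(1+\log(1/\eta))$. This fixes $M$ and $\delta$.

For dyadic $s$, Lemma 4.5 shows that the cells $v\subset b$ with $2s\le t_v<4s$ contribute at most $Cs\,\mathbb P(E_b\mid\mathcal T)$ to $\Phi$. Choose a dyadic $s_0$, depending on the volume of $B_w$, so that the cells with $t_v<2s_0$ contribute at most 1 in total. Summing over the finitely many $s\ge s_0$ gives, for large $N$,
$$\Phi\le1+C\sum_b\mathbb P(E_b\mid\mathcal T).$$

Split the cubes into $C(M)$ classes so that the sets $W_b$ within each class are disjoint. It follows that there is $K=K(\eta)$ with this property: on $\{\Phi>K\}$ we can select, as a function of $\mathcal T$, a family of cubes with disjoint $W_b$ and
$$\log(1/\eta)\le\sum_b\mathbb P(E_b\mid\mathcal T)\le1+\log(1/\eta).\tag{4.6}$$
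Take $J$ and $j$ from Lemma 4.4, with $w=\max(3J,4M+30)$.

Let $\mathcal F$ be generated by the set of $p_0$-open edges inside $\{t\ge3\}$, and put
$$A^*=\{x:\ \mathbb P(x\not\leftrightarrow T\mid\mathcal F)\le\eta\}.$$
Condition on a record with $\Phi>K$. The selected events $E_b$ are independent. By (4.6), at least one occurs with probability at least $1-\eta$.

On $E_b$, let $x_b$ be the first vertex of $\mathcal G_b$ that is joined to $H\cup U$ in $W_b$. Given $\mathcal T$ and all labels inside $W_b$, the edges generating $\mathcal F$ that are not inside $S_b$ still have their original law. Since $x_b$ is a seed, Markov's inequality shows that $x_b\notin A^*$ with conditional probability at most $\varepsilon/\eta$. By (4.6), the probability that this happens for some selected $b$ is at most $\eta$.

With Lemma 4.4, this gives $\mathbb P(o\leftrightarrow A^*)\ge\mathbb P(o\leftrightarrow B)-4\eta$. Given $\mathcal F$, the edges are independent and $A^*$ is deterministic. Apply (1.2) conditionally on $\mathcal F$ and take expectations. ∎

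**Corollary 4.7.** Let $\eta>0$. For all large integers $\ell$, and then all large $N$, the following holds. Let $y\in\mathbb Z^d$. Suppose all edges in $\Lambda_{9\ell}(y)$ have probability $p$, the rest of the finite subgraph is arbitrary, and $o\notin\Lambda_{9\ell}(y)$. Then
$$\mathbb P\big(o\leftrightarrow\Lambda_{5\ell}(y),\ o\not\leftrightarrow\Lambda_{4\ell}(y)\big)\le\eta.$$

*Proof.* Take $w$ from Lemma 4.6 for $\eta/(5d)$. Let $\ell\ge d(w+1)$ and $L=2\ell$. For $0\le i\le d$, let $B^{(i)}$ be the rectangle centred at $y$ whose half-side is $3\ell+i(w+1)$ in the first $i$ coordinates and $5\ell+i(w+1)$ in the others.

For $x\in B^{(i-1)}_w$, take the $L$-face with index $i$ whose signs all point towards $y$. It lies in $B^{(i)}$. Applying Lemma 4.6 $d$ times gives
$$\mathbb P(o\leftrightarrow B^{(d)})\ge\mathbb P(o\leftrightarrow B^{(0)})-\eta.$$
Finally, $B^{(d)}\subset\Lambda_{4\ell}(y)\subset\Lambda_{5\ell}(y)=B^{(0)}$. ∎

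### 4.5 Proof of Proposition 4.1

Choose $\eta$ with $80\eta/\varepsilon_0\le\min(\varepsilon_0/2,\ s_*/(4d))$. Take $\ell\ge M_0+2$ as in Corollary 4.7. For $v\in\mathbb Z_+^2$ put
$$Q_v=20\ell v+[-10\ell,10\ell)^d,\qquad T_v=\Lambda_{4\ell}(20\ell v).$$
Let $\Sigma=\{x\in Q_0:\hat x_1<-10\ell+1\}$. Condition on the event that all edges in $\Sigma$ are open, which has positive probability, and fix $o\in\Sigma$.

Examine sites as in (OP). To examine $v$, let $E$ be the union of $Q_v$ and all blocks examined earlier, and reveal all edges inside $E$. Declare $v$ successful if $o\leftrightarrow T_v$ in $E$ and, for $e=e_1,e_2$,
$$\mathbb P\big(o\leftrightarrow T_{v+e}\text{ in }E\cup Q_{v+e}\ \big|\ \text{edges in }E\big)\ge1-\varepsilon_0/2.\tag{4.7}$$

Condition on the past just before $v$ is examined. Apply Corollary 4.7 on $E\cup Q_{v+e}$, with the conditional edge probabilities, at the points $y_k=20\ell v+k\ell e$ for $1\le k\le20$. Since $\Lambda_{4\ell}(y_{k-1})\subset\Lambda_{5\ell}(y_k)$, we get
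$$\mathbb P\big(o\leftrightarrow T_v\text{ in }E,\ o\not\leftrightarrow T_{v+e}\text{ in }E\cup Q_{v+e}\ \big|\ \text{past}\big)\le20\eta.$$
By Markov's inequality,
$$\mathbb P(v\text{ succeeds}\mid\text{past})\ge\mathbb P(o\leftrightarrow T_v\text{ in }E\mid\text{past})-80\eta/\varepsilon_0.$$

For $v=0$, the first term on the right is at least $s_*/(2d)-o(1)$, by (4.1) and symmetry. For $v\ne0$, a predecessor satisfied (4.7) with target $T_v$. No edge touching $Q_v$ has been revealed since then, so the first term is at least $1-\varepsilon_0/2$.

By (OP), $o$ lies in an infinite cluster with positive probability. ∎

## 5. Dimensions $d\ge4$: proof of Theorem 3

Put $\beta=(8\pi^2\sigma^4)^{-1}\lim N/\rho$ if $d=4$, and $\beta=1+\sum_{m\ge3}\frac{m+1}2u_m$ if $d\ge5$. We must prove that $n(Np_c-1)\to\beta$.

For fixed $\lambda\ge1$, let
$$z=1-\lambda/n,\qquad p_0=z/N,\qquad G=\sum_{k\ge0}z^kP^k,\qquad\chi_0=n/\lambda.$$
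Let $\chi$ be the expected cluster size at $p_0$.

### 5.1 The susceptibility

**Lemma 5.1.** With $C$ independent of $\lambda$,
$$\limsup_{N\to\infty}\Big|\frac\chi n-\frac1\lambda+\frac\beta{\lambda^2}\Big|\le\frac C{\lambda^3}.$$

*Proof.* A *bubble graph* from $0$ to $x$ consists of a cycle, a path from $0$ to one vertex of the cycle, and a path from a different vertex of the cycle to $x$. The three pieces are otherwise disjoint, and the paths may be trivial. An *ear* of a subgraph is an open path, edge-disjoint from it, joining two distinct vertices of it.

Let $Z_x$ count open paths from $0$ to $x$. Let $Y_x$ count open bubble graphs from $0$ to $x$, and let $Y_x^*$ count those with no ear. We claim that
$$Z_x-Y_x\le\mathbf 1\{0\leftrightarrow x\}\le Z_x-Y_x^*.\tag{5.1}$$

For the first inequality, give the edges generic positive lengths. Let $\pi$ be an open path from $0$ to $x$ that is not the shortest. The shortest path has an excursion from $\pi$ that is shorter than the segment of $\pi$ with the same ends. So $\pi$ is the longer of the two paths in some open bubble graph. Hence $Y_x\ge Z_x-1$.

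For the second, an open bubble graph with no ear contains every open path from $0$ to $x$. So if $Y_x^*>0$, then $Y_x^*=1$ and $Z_x=2$.

To compute expectations, consider abstract shapes. A shape consists of a cycle $c_0,\dots,c_{m-1}$ with $m\ge2$, a tail of length $k$ from a root to $c_0$, and a tail of length $k'$ attached at $c_i$, where $0\le i<m$. It has $K=k+k'+m$ edges. Give weight $p_0^K$ to each adjacency-preserving map $f$ from the shape to $V$ that sends the root to $0$. The total weight for one shape is $z^KP^m(0,0)$.

Maps with $i=0$ are walks with a marked pair of times at which they visit the same vertex. The injective maps among them are the walks with exactly one such pair. Injective maps with $i\ne0$ and $m\ge3$ represent each bubble graph twice. Therefore
$$\sum_x\mathbb EZ_x=\chi_0-\chi_0^2\sum_{m\ge2}z^mP^m(0,0)+O(\mathrm{Err}),$$
and both $\sum_x\mathbb EY_x$ and $\sum_x\mathbb EY_x^*$ equal
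$$\chi_0^2\sum_{m\ge3}\frac{m-1}2z^mP^m(0,0)+O(\mathrm{Err}).$$
Here
$$\mathrm{Err}=\sum_{\text{shapes}}\ \sum_fp_0^K\sum_{u\ne u'}G(f(u),f(u')).$$
Since $G(x,x)\ge1$, this accounts for non-injective maps as well as for ears.

By (2.1), $P^rG\le Cr^{1-d/2}/N$ entrywise for $r\ge1$. Fix a shape. A pair $u,u'$ contributes at most $Cz^Kh_mr^{1-d/2}/N$ to $\mathrm{Err}$, where $r$ is chosen as follows.

* If both are on the cycle, $r$ is their distance. The longer arc gives the factor $Ch_m$, and the shorter arc is convolved with $G$.
* If both are in one tail, $r$ is their distance.
* Otherwise, one lies at depth $r\ge1$ in a tail not containing the other.

In the last two cases we convolve $G$ with those $r$ free steps. There are $O(K)$ pairs for each $r$.

Put $l(K)=\log(2K)$ if $d=4$ and $l(K)=1$ otherwise. Summing over pairs and over $i$,
$$\mathrm{Err}\le\frac CN\sum_{k,k',m}mh_m\,z^KK\,l(K).$$
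Now $Kl(K)z^{K/2}\le C\chi_0l(n)$, $l(n)/N\le C/n$, and $\sum_mmh_mz^{m/2}\le C/n$. Hence $\mathrm{Err}\le C\chi_0^3/n^2=Cn/\lambda^3$.

By (5.1),
$$\chi=\chi_0-\chi_0^2\Big(\frac{z^2}N+\sum_{m\ge3}\frac{m+1}2z^mP^m(0,0)\Big)+O(n/\lambda^3).$$
The bracket is $(\beta+o(1))/n$. For $d\ge5$ this follows from (2.1) and dominated convergence. For $d=4$ it follows from (2.1), (2.2) and $\sum_mz^m/m\sim\log N$. ∎

**Lower bound on $p_c$.** Add to the $p_0$-percolation an independent percolation with parameter $p_1$. By BK, the expected cluster size of the union is at most $\chi\sum_k(Np_1\chi)^k$. Hence $Np_c\ge Np_0+(1-p_0)/\chi$. By Lemma 5.1, for large $\lambda$,
$$\liminf n(Np_c-1)\ge-\lambda+\big(\lambda^{-1}-\beta\lambda^{-2}+C\lambda^{-3}\big)^{-1}.$$
The right side tends to $\beta$ as $\lambda\to\infty$.

### 5.2 The upper bound

Fix $\theta>\beta$. Let $\omega_0,\omega_1$ be independent percolations with parameters $p_0$ and $p_1=(\theta+\lambda)/(nN)$. Their union has parameter at most $(1+\theta/n)/N$, so it suffices to show that it percolates. We treat whole $\omega_0$-clusters as the individuals of a branching process.

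**The mean kernel.** By Lemma 5.1 we can fix $\lambda$ so that $\liminf Np_1\chi>1$. Put
$$\tau(y,x)=\mathbb P_{p_0}(y\leftrightarrow x\text{ in }\Lambda_L(y)),\qquad D=Np_1P\tau.$$
By Hoeffding's inequality, the total $p_0$-weight of walks leaving $\Lambda_L$ is an arbitrarily small multiple of $n$ when $L$ is large. So we can fix $L$ such that the total mass of $D$ lies in $[m,C]$ for all large $N$, for some $m>1$.

The normalised kernel is a step distribution of range at most $L+1$ with the symmetries of the cube. Its variance is bounded below, since (2.1) gives $D(0,\Lambda_r)\le Cr^2+o(1)$.

Put $Q_v=\sqrt T(v+[0,1)^d)$. By the multivariate Berry–Esseen theorem, we can fix a large square integer $T$ such that
$$D^T(x,Q_{v+e})\ge cm^T\ge2\qquad(x\in Q_v,\ e=e_1,e_2).\tag{5.2}$$
Let $\Omega_v$ be the neighbourhood of $Q_v$ of radius $\sqrt T+(T+1)(L+1)$.

**Packets.** Define
$$\mathcal E(W)=\langle PW,GPW\rangle,\qquad\nabla=\sum_{k\ge1}k^2z^kh_k.$$
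The entries of $P^2G^3$ are at most $C\nabla$. Also $\nabla\to0$; for $d=4$ it is $O(1/\log N)$.

Given a constant $K$, a *packet* at $v$ is a set $W\subset Q_v$ with $|W|=\lceil Kn^2\rceil$ and $\mathcal E(W)\le\sqrt\nabla\,n^2$. Packets exist for large $N$, because a uniformly chosen set of this size satisfies
$$\mathbb E\,\mathcal E(W)\le C(n^2/N+n^5/|Q_v|)\le Cn^2\nabla.$$

**The exploration.** Declare a packet at the origin discovered, and examine sites as in (OP). At $v$, start from its packet $W_0$ and run $T$ rounds.

In each round, let $H$ be the set of all vertices discovered so far in $\Omega_v$. Reveal the $\omega_1$-edges from $W_i$ to $\Omega_v\setminus H$. Then discover, one vertex at a time, the $\omega_0$-clusters of their endpoints in $\Omega_v\setminus H$. Their union is $W_{i+1}$.

Stop and declare failure as soon as more than $C_2Kn^2$ vertices have been discovered during this examination, or if $\mathcal E(W_{i+1})>\sqrt\nabla\,n^2$. Otherwise $v$ succeeds if $W_T$ has at least $Kn^2$ vertices in each of $Q_{v+e_1}$ and $Q_{v+e_2}$. Since $\mathcal E$ is monotone, success supplies a packet at both sites.

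Each round uses only edge variables that have not been revealed before. Only boundedly many examinations can touch a given $\Omega_v$, so $|H|=O(n^2)$ at all times.

**One round.** Condition on the past, and write $W=W_i$ and $W'=W_{i+1}$. We have $|W|=O(n^2)$ and $\mathcal E(W)=o(n^2)$.

Apply (2.3) with marking intensity $Np_1PW$. For $0\le f\le C$ this gives
$$\mathbb E|W'|\le C|W|,\qquad\operatorname{Var}\langle W',f\rangle\le Cn^2|W|,\tag{5.3}$$
$$\mathbb E\,\mathcal E(W')\le C\nabla\big(|W|^2/n^2+|W|\big)=O(n^2\nabla).\tag{5.4}$$
The constants in (5.3) do not depend on $K$ or $C_2$.

Fix $e$ and let $f_i=D^{T-i}\mathbf 1_{Q_{v+e}}$. We claim that
$$\mathbb E\langle W',f_{i+1}\rangle\ge\langle W,f_i\rangle-o(n^2).\tag{5.5}$$
Consider edges $wy$ with $w\in W\cap\operatorname{supp}f_i$ and $y\notin H$. A vertex $x$ belongs to $W'$ if such an edge is $\omega_1$-open and $y$ is joined to $x$ by an $\omega_0$-open path in $\Lambda_L(y)\setminus H$. Apply the first two terms of inclusion–exclusion over these edges. If $H$ is ignored, the first term is $\langle W,Df_{i+1}\rangle=\langle W,f_i\rangle$. There are two losses to bound.

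*Loss from $H$.* Let $u(y)=\mathbb E_y[z^{\tau_H}]$, where $\tau_H\ge0$ is the time at which the random walk first hits $H$. Walks from $y$ that meet $H$ have total weight $\chi_0u(y)$. So the loss is at most $C\langle PW,u\rangle$.

We have $u=Ge_H$, where $e_H=(\mathrm{Id}-zP)u$ satisfies $0\le e_H\le\mathbf 1_H$. Thus $\langle e_H,Ge_H\rangle\le|H|$. Since $G$ is positive definite,
$$\langle PW,u\rangle\le\mathcal E(W)^{1/2}|H|^{1/2}=o(n^2).$$

*Loss from pairs of edges.* By BK, the probability that $y$ and $y'$ are both connected to $x$ is at most $\sum_aG(y,a)G(y',a)G(a,x)$. So this loss is at most
$$C(Np_1)^2\chi_0\|GPW\|_2^2\le\frac Cn\,\mathcal E(W)^{1/2}\langle PW,G^3PW\rangle^{1/2}\le\frac Cn\,\mathcal E(W)^{1/2}|W|\sqrt\nabla=o(n^2).$$
This proves (5.5).

**Conclusion.** By (5.3) and Markov's inequality, choose $C_2$, independently of $K$, so that the size limit is exceeded with probability at most $\varepsilon_0/3$. By (5.4), the limit on $\mathcal E$ is exceeded with probability $O(\sqrt\nabla)=o(1)$.

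By (5.3), (5.5) and Chebyshev's inequality, each round satisfies
$$\langle W_{i+1},f_{i+1}\rangle\ge\langle W_i,f_i\rangle-Kn^2/T$$
except with probability at most $CC_2/K$. Choose $K$ so that these exceptions, over all rounds and both choices of $e$, have total probability at most $\varepsilon_0/3$.

By (5.2), $\langle W_0,f_0\rangle\ge2Kn^2$. So outside the exceptional events, $|W_T\cap Q_{v+e}|\ge Kn^2$ for both choices of $e$. For large $N$, every examined site therefore succeeds with conditional probability at least $1-\varepsilon_0$.

By (OP), with positive probability infinitely many vertices are connected to the finite initial packet. Hence $\limsup n(Np_c-1)\le\theta$. Letting $\theta\downarrow\beta$ proves Theorem 3. ∎
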